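\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Dp}{\nabla_{\!\phi}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Unique continuation through singularities]{Unique continuation through singularities for the three-dimensional stochastic Navier--Stokes equations}
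\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study suitable weak solutions of the three-dimensional Navier--Stokes equations with a pointwise multiplicative noise which is isotropic, has a power-law spectrum and may be arbitrarily small. We prove that, almost surely, two solutions whose vorticities agree on some open set at some time agree everywhere at all earlier times. The time may be random and singular, and no boundary conditions are imposed. In particular, suitable weak solutions never merge, and no adapted boundary or localized control steers one of them exactly onto another. Earlier backward uniqueness theorems for stochastic Navier--Stokes equations were restricted to strong solutions. Without noise our local statement is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}\label{sec:intro}

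Two strong solutions of the Navier--Stokes equations in a bounded or periodic domain which agree at one instant agree at all earlier ones. This is a classical consequence of logarithmic convexity, see Agmon and Nirenberg \cite{AN}, Bardos and Tartar \cite{BT} and Ghidaglia \cite{Gh}. Unique continuation from an open set was studied by Masuda \cite{Ma} and by Fabre and Lebeau \cite{FL}. Backward uniqueness for bounded mild solutions in $\R^3$ is due to Lei, Yang and Yuan \cite{LYY}.

For weak solutions in three dimensions the problem is to cross a singular time, where the bounds on the velocity used in these proofs are lost. Partial regularity \cite{CKN} does not remove the difficulty, because backward uniqueness is not a local property. A solution can be brought to rest by a force supported in a small ball \cite{FGIP}, and a singularity might conceivably act in the same way on the difference of two flows. In the whole space and for zero final data one can argue from spatial infinity, as Escauriaza, Seregin and \v{S}ver\'ak do in \cite{ESS}, but this is not possible in a bounded domain. Below the energy class, backward uniqueness fails \cite{BV}.

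The stochastic theory has had the same limitation. Brze\'zniak and Neklyudov \cite{BN} proved backward uniqueness for the equations with multiplicative noise in the class $C_tH^1\cap L^2_tH^2$, and Barbu and R\"ockner \cite{BR} proved it for strong solutions of the tamed equations. Partial regularity is known for additive noise \cite{FR}, and the singular times have been estimated for multiplicative noise \cite{Ag}. We know of no published backward uniqueness or unique continuation theorem for a pair of weak solutions at a singular time.

Here we prove such a theorem for a class of multiplicative noises. We do not show that the noise prevents singularities. We show that it makes backward uniqueness a \emph{local} property of adapted solutions, so that the singular set can be bypassed. The problems without noise and with purely additive noise are not solved in this paper.

The underlying mechanism, that noise returns energy from high to low frequencies, was used by Hairer and Rosati \cite{HR} and by Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} to bound Lyapunov exponents of linear equations on the torus from below. The closest local result known to us is due to Huang and Liu \cite{HL}. They construct a one-dimensional stochastic heat equation which is not null controllable by one localized control. Our setting has an additional difficulty: through the pressure, whatever happens outside a ball acts inside it instantly and with a strength that we cannot bound relative to the solution. We deal with this by applying the It\^o formula to the logarithm of a weighted negative Sobolev norm of the vorticity. The It\^o correction is nonnegative, for the same reason that planar Brownian motion does not hit points, and it controls the full velocity, including its harmonic part. High frequencies are absorbed by the Dirichlet quotient which appears, as in \cite{BT,BN}, when the logarithm of a stronger norm is differentiated.

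The rest of this section contains the assumptions and the two main theorems. In Section \ref{sec:NS} we derive the theorem on the Navier--Stokes equations from a theorem on linear systems, which is proved in Section \ref{sec:lin}. Section \ref{sec:appl} contains applications and examples. The known results that we use are stated in the Appendix.

\medskip

Let $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ be a filtered probability space satisfying the usual conditions and let $T<\infty$. Let $\cO$ be a connected open subset of $\T^3=(\R/2\pi\mathbb Z)^3$, possibly $\T^3$ itself. The values of the period and of the viscosity play no role, so every bounded domain of $\R^3$ is included. We write $\lb\cdot,\cdot\rb$ for the $L^2$ pairing, $\Pi$ for the Leray projection on $\T^3$, and $\lb\xi\rb=(1+|\xi|^2)^{1/2}$. We consider
\begin{equation}\label{eq:SNS}
du+(u\cdot\nabla u-\Delta u)\,dt+\nabla dP=\sum_{l=1}^Lg_l(u)\,dW_l,\qquad \diver u=0\quad\text{in }\cO\times(0,T],
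\end{equation}
under the following assumptions.

\begin{trivlist}
\item[\textbf{(A1)}] There is $\alpha>0$ such that, with $a=\alpha+\frac32$, the numbers $q_k$, $k\in\mathbb Z^3$, satisfy $C^{-1}\lb k\rb^{-2a}\le q_k\le C\lb k\rb^{-2a}$. The sequence $(\sigma_n)$ enumerates the functions $\sqrt{q_k}\cos(k\cdot x)$ and $\sqrt{q_k}\sin(k\cdot x)$, and
\[
W_l(x,t)=\sum_n\sigma_n(x)\beta^{l,n}(t),
\]
where the $\beta^{l,n}$ are independent standard $\R^3$-valued $(\mathcal F_t)$-Brownian motions.

\item[\textbf{(A2)}] The map $g=(g_1,\dots,g_L):\R^3\to\R^L$ is smooth, $|g(u)|\le C(1+|u|)$, and there is a smooth map $g^\dagger:\R^L\to\R^3$ with $g^\dagger(g(u))=u$ for all $u\in\R^3$.
\end{trivlist}

The basic example is $L=3$ and $g(u)=\eta u$ with any $\eta\neq0$. The velocity is then multiplied by a random matrix field with independent entries. Constant components of $g$ add an additive noise.

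Let $\mathcal E$ be the class of adapted divergence-free processes whose paths belong to $C_{\rm w}([0,T];L^2(U))\cap L^2(0,T;H^1(U))$ for every open $U\Subset\cO$. Put $m=11/2$. The next definition is a local form of the one used in \cite{FR,Ro}.

\begin{definition}\label{def:sol}
A process $u\in\mathcal E$ is a suitable weak solution of \eqref{eq:SNS} if there is $z\in\mathcal E$, with paths in $L^\infty(0,T;L^m_{\rm loc}(\cO))$, such that the following hold almost surely.

\emph{(i)} For every $\varphi=\curl\psi$ with $\psi\in C_c^\infty(\cO;\R^3)$,
\[
d\lb z,\varphi\rb=\lb z,\Delta\varphi\rb\,dt+\sum_{l,n}\lb g_l(u)\sigma_n,\varphi\rb\cdot d\beta^{l,n}.
\]

\emph{(ii)} The field $v=u-z$ and some $p\in L^{3/2}_{\rm loc}(\cO\times(0,T])$ satisfy, in the sense of distributions, $\partial_tv-\Delta v+\diver(u\otimes u)+\nabla p=0$ and
\begin{equation}\label{eq:LEI}
(\partial_t-\Delta)\tfrac{|v|^2}2+|\nabla v|^2+\diver\Big(pv+\big(\tfrac{|v|^2}2+v\cdot z\big)u\Big)\le z\cdot(u\cdot\nabla v).
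\end{equation}
\end{definition}

\begin{theorem}\label{thm:NS}
Assume \textbf{\emph{(A1)}} and \textbf{\emph{(A2)}}. Let $u_1,u_2$ be suitable weak solutions of \eqref{eq:SNS} driven by the same noise. Then there is an event of probability one on which the following holds for all $t\in(0,T]$ and all nonempty open sets $U\subset\cO$:
\[
\curl u_1(t)=\curl u_2(t)\ \text{ in }U\qquad\Longrightarrow\qquad u_1=u_2\ \text{ in }\cO\times[0,t].
\]
\end{theorem}

\begin{remark}
There are no boundary conditions and no moment assumptions. The filtration may be larger than that of the noise, so martingale solutions are allowed. Since the null set does not depend on $t$, the theorem applies at every random time, including singular times.
\end{remark}

Theorem \ref{thm:NS} rests on a result for linear systems in a ball. Fix once and for all
\[
s=\alpha+\tfrac78\qquad\text{and a non-integer }\gamma\in(s,\alpha+1).
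\]

\begin{theorem}\label{thm:lin}
Assume \textbf{\emph{(A1)}}. Let $B$ be a ball of radius $R\le1$, let $B'$ be the concentric ball of radius $2R$, and let $\tau\le T$ be a stopping time. Let $w$ be an adapted divergence-free process with paths in $C_{\rm w}([0,\tau];L^2(B'))\cap L^2(0,\tau;H^1(B'))$. Let $b$ and $G=(G_1,\dots,G_L)$ be progressively measurable fields such that, on $[0,\tau]$,
\begin{equation}\label{eq:lin}
d\lb w,\varphi\rb=\big(\lb w,\Delta\varphi\rb+\lb b\otimes w+w\otimes b,\nabla\varphi\rb\big)\,dt+\sum_{l,n}\lb G_l\sigma_n,\varphi\rb\cdot d\beta^{l,n}
\end{equation}
for every $\varphi=\curl\psi$ with $\psi\in C_c^\infty(B';\R^3)$. Suppose that there is a constant $\Lambda$ such that, almost surely, for a.e.\ $t<\tau$ there are matrix fields $J,K$ with
\begin{equation}\label{eq:JK}
G=Jw,\quad w=KG,\quad \|w\|_{L^2(B')}+\|b\|_{C^\gamma(B')}+\|J\|_{C^\gamma(B')}+\|K\|_{C^\gamma(B')}\le\Lambda .
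\end{equation}
Then, almost surely, if $\curl w(0)\not\equiv0$ in $B$, then $\curl w(t)\not\equiv0$ in $B$ for all $t\in[0,\tau]$.
\end{theorem}

\section{Proof of Theorem \ref{thm:NS} on unique continuation for weak solutions}\label{sec:NS}

In this section we take Theorem \ref{thm:lin} for granted. Put $w=u_1-u_2$ and $G=g(u_1)-g(u_2)$. Then \eqref{eq:lin} holds in $\cO$ with $b=\frac12(u_1+u_2)$. We first deduce Theorem \ref{thm:NS} from the following lemma.

\begin{lemma}\label{lem:prop}
Almost surely, for every ball $B_0\Subset\cO$ of radius at most $1$ and all $0<t_0<t_1\le T$: if $\curl w(t_0)\not\equiv0$ in $B_0$, then $\curl w(t_1)\not\equiv0$ in every nonempty open $U\subset B_0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:NS}]
Let $\curl w(t)=0$ in $U$. Suppose that $\curl w(t_0)\not\equiv0$ in some ball, where $0<t_0<t$. Join this ball to $U$ by a finite chain of overlapping balls, and divide $[t_0,t]$ into as many intervals. Repeated use of Lemma \ref{lem:prop} gives $\curl w(t)\not\equiv0$ in $U$, a contradiction. Hence $\curl w=0$ in $\cO\times(0,t)$.

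Let $\psi$ run through a countable dense set of test fields. The continuous semimartingales $\lb w,\curl\psi\rb$ vanish on $[0,t]$. Outside one null set, their quadratic variations are uniform limits of sums of squared increments along deterministic partitions, so these vanish on $[0,t]$ too. Thus
\[
\int_0^t\sum_{l,n}|\lb G_l\sigma_n,\curl\psi\rb|^2\,dt'=0 .
\]
Since every $q_k$ is positive, $G_l\curl\psi=0$ for all $l$ and $\psi$ at almost every time in $(0,t)$. Therefore $g(u_1)=g(u_2)$ almost everywhere in $\cO\times(0,t)$. By \textbf{(A2)} and weak continuity, $u_1=u_2$ on $[0,t]$.
\end{proof}

For Lemma \ref{lem:prop} we need a crude form of partial regularity. Below, $\mathcal H^k$ is the Euclidean Hausdorff measure in space-time, and neighbourhoods are relative to $\cO\times(0,T]$.

\begin{lemma}\label{lem:reg}
Let $u$ be a suitable weak solution. Almost surely there is a relatively closed set $S\subset\cO\times(0,T]$ with $\mathcal H^3(S)=0$ such that $u\in L^\infty_tC^\gamma_x$ near every point outside $S$.
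\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
Let $S$ be the set of points having no neighbourhood in which $u\in L^\infty_tL^m_x$.

\textbf{Step 1:} \emph{the size of $S$.} This step is pathwise. Fix a ball $U\Subset\cO$. The norm of $e^{t\Delta}\Pi\diver:L^{m/2}\to L^m$ is $O(t^{-1/2-3/(2m)})$, which is integrable at $0$. By the contraction principle there is $\delta>0$ such that, for every $t_0$, the equation
\[
y(t)=-\int_{t_0}^te^{(t-t')\Delta}\Pi\diver(\bar z\otimes\bar z)\,dt',\qquad \bar z=\mathbf 1_Uz+y,
\]
has a solution $y\in L^\infty_tL^m(\T^3)$ on $[t_0,(t_0+\delta)\wedge T]$. Since $\bar z\otimes\bar z\in L^\infty_tL^{m/2}_x\subset L^2_{t,x}$, we have $y\in L^2_tH^1_x$, with a pressure $p_y\in L^\infty_tL^{m/2}_x$. In $U$ the field $\bar z$ is divergence-free, and $\bar v=v-y=u-\bar z$ and $\bar p=p-p_y$ solve \eqref{eq:JS1}.

To check \eqref{eq:JS2}, write $p_v=p$ and
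\[
\mathcal L(v,y)=(\partial_t-\Delta)(v\cdot y)+2\nabla v:\nabla y+\diver(p_vy+p_yv).
\]
Mollifying the equations for $v$ and $y$ gives
\[
\mathcal L(y,y)=-2y\cdot\diver(\bar z\otimes\bar z),\qquad \mathcal L(v,y)=-y\cdot(u\cdot\nabla u)-v\cdot\diver(\bar z\otimes\bar z).
\]
The products pass to the limit because $\bar z\otimes\bar z\in L^2_{t,x}$, $u\cdot\nabla u\in L^{5/4}_{t,x}$ and $y\in L^5_{t,x}$. For a.e.\ $t$ all the fields are in $H^1(U)$, so we may integrate the cubic terms by parts in $x$ before integrating in $t$. In this sense \eqref{eq:LEI} reads $\frac12\mathcal L(v,v)\le-v\cdot(u\cdot\nabla u)$. By bilinearity,
\[
\tfrac12\mathcal L(\bar v,\bar v)\le-\bar v\cdot\diver(u\otimes u-\bar z\otimes\bar z),
\]
which is \eqref{eq:JS2}.

Let $(x,t)\in S$ lie in this cylinder. Apply Theorem \ref{thm:JS}, rescaled to the parabolic cylinder of radius $r$ with top $(x,(t+r^2/8)\wedge T)$. The rescaled $L^m$ norm of $\bar z$ tends to $0$ with $r$, because $m>5$. Since $\bar v$ is not bounded near $(x,t)$, the integral of $|\bar v|^3+|\bar p|^{3/2}$ over the Euclidean ball of radius $2r$ about $(x,t)$ is at least $\eps_1r^2$ for all small $r$. By Vitali's covering lemma $S$ has locally finite $\mathcal H^2$ measure. Hence $\mathcal H^3(S)=0$.

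\textbf{Step 2:} \emph{higher regularity.} Consider the finite chain of spaces
\[
\mathcal X_0=L^m,\qquad \mathcal X_1=L^{15},\qquad \mathcal X_i=C^{\gamma_i}\quad(i\ge2),
\]
where the $\gamma_i$ are non-integers, $\gamma_2=\frac12$, $\gamma_i<\gamma_{i+1}<\min(\gamma_i,\alpha)+1$, and the last one is $\gamma$. We claim that almost surely $u\in L^\infty_t\mathcal X_{i+1}$ near every point near which $u\in L^\infty_t\mathcal X_i$.

Fix a rational ball $U\Subset\cO$, a cut-off $\omega\in C_c^\infty(U)$ equal to $1$ on the concentric ball $U'$ of half the radius, times $t_0<t_1$ in $\mathbb Q\cup\{T\}$, and an integer $n$. Let $\iota(t)$ be the indicator of $\{\|u(t)\|_{\mathcal X_i(U)}\le n\}$. On $\T^3$ define
\[
z'(t)=\sum_l\int_{t_0}^te^{(t-t')\Delta}\Pi\big(\iota\,\omega\, g_l(u)\,dW_l\big),\qquad
v'(t)=-\int_{t_0}^te^{(t-t')\Delta}\Pi\diver(\iota\,\omega\,u\otimes u)\,dt'.
\]
If $\mathcal X_i=L^r$, then Theorem \ref{thm:conv} and the smoothing of the heat semigroup give $z'\in L^\infty_tH^{\theta,r}$ and $v'\in L^\infty_tH^{\theta,r/2}$ for every $\theta<1$. If $\mathcal X_i=C^{\gamma_i}$, take $0\le\mu<\min(\gamma_i,\alpha)$ and $2\le r<\infty$. The Gaussian series with terms $\sigma_n$ converges in $H^{\mu,r}$, since $\sum q_k\lb k\rb^{2\mu}<\infty$. With Lemma \ref{lem:mult} we get $z',v'\in L^\infty_tH^{\mu+\theta,r}$. In every case the Sobolev embedding gives $z',v'\in L^\infty_t\mathcal X_{i+1}$.

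Consider the event that $\iota=1$ a.e.\ on $(t_0,t_1)$. On it, by the local property of the It\^o integral, the curl of $u-z'-v'$ solves the heat equation in $U'\times(t_0,t_1)$. This field is also divergence-free and belongs to $L^\infty_tL^2_x$. By interior parabolic and div--curl estimates, all its spatial derivatives are locally bounded in $U'\times(t_0,t_1]$. There are countably many choices of $U,t_0,t_1,n$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prop}]
By Fubini's theorem there is a deterministic countable dense set $\mathcal T\subset(0,T)$ such that almost surely $w(t)\in H^1_{\rm loc}(\cO)$ for all $t\in\mathcal T$. Fix $t_*\in\mathcal T$, a vector $c\in\mathbb Q^3$, an integer $n$, and a rational ball $B$ of radius at most $1$ whose triple lies in $\cO$. Put $\tilde u_i(x,t)=u_i(x+ct,t_*+t)$, and define $\tilde w$ and $\tilde G$ in the same way.

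Translation by $ct$ rotates each pair $\cos(k\cdot x)$, $\sin(k\cdot x)$. By L\'evy's theorem the translated noise again has the form \textbf{(A1)}. Thus $\tilde w$ satisfies \eqref{eq:lin} with $b=\frac12(\tilde u_1+\tilde u_2)-c$. Let $\tau$ be the infimum of the $t$ for which
\[
\big\{t'\le t:\ \|\tilde u_1(t')\|_{C^\gamma(B')}+\|\tilde u_2(t')\|_{C^\gamma(B')}>n\big\}
\]
has positive measure, truncated at $T-t_*$ and at the time when the moving triple ball leaves $\cO$. This is a stopping time. Condition \eqref{eq:JK} holds with a constant $\Lambda$ and
\[
J=\int_0^1g'(\tilde u_2+r\tilde w)\,dr,\qquad K=\int_0^1(g^\dagger)'\big(g(\tilde u_2)+r\tilde G\big)\,dr .
\]
We discard the null sets given by Theorem \ref{thm:lin} for these countably many choices, and argue pathwise from now on.

Let $S$ be the union of the sets given by Lemma \ref{lem:reg} for $u_1$ and $u_2$. By weak continuity there is $t_*\in\mathcal T\cap(t_0,t_1)$ such that $\curl w(t_*)$ is a nonzero element of $L^2(B_0)$. Take $x_0\in B_0$ in its support and $c\in\mathbb Q^3$ with $x_0+c(t_1-t_*)\in U$. The points $x$ near $x_0$ for which the segment
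\[
\{(x+c(t-t_*),t):\ t_*\le t\le t_1\}\subset B_0\times(0,T]
\]
meets $S$ lie in a Lipschitz image of $S$, which is a Lebesgue null set in $\R^3$. The support of $\curl w(t_*)$ has positive measure in every neighbourhood of $x_0$. So it contains a point $x$ whose segment avoids $S$ and ends in $U$.

Take a sufficiently small rational ball $B\ni x$. By compactness of the segment, $\tau\ge t_1-t_*$ for large $n$. Theorem \ref{thm:lin} now gives $\curl w(t_1)\not\equiv0$ in $B+c(t_1-t_*)\subset U$.
\end{proof}

\section{Proof of Theorem \ref{thm:lin} on the persistence of vorticity}\label{sec:lin}

\subsection{Weighted norms}
For $\eps>0$ put
\[
\mu_0=(1-\eps)(1-\alpha),\qquad \mu_1=\mu_0-2(1+2a)\eps,\qquad \mu_2=\mu_1-2+2\eps .
\]
Fix $\eps\le1/50$, and then an even integer $N>s+1$, so that
\begin{equation}\label{eq:par}
\tfrac74-s(1-\eps)\le\mu_1,\qquad \frac{2\max(2-\mu_1,\,1+a)}{N-s-1}\le\frac\eps4 .
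\end{equation}
The first condition holds for small $\eps$, since at $\eps=0$ it reads $\frac78-\alpha\le1-\alpha$. In this section $c$, $C$ and the constants in $\lesssim$ and $\asymp$ are deterministic and depend only on $(q_k)$, $L$, $R$, $\Lambda$, $\gamma$, $\eps$ and $N$.

Let $x_B$ be the centre of $B$. In $B$ define
\[
d=1-|x-x_B|^2/R^2,\qquad \phi=1/d,\qquad \chi=e^{-\phi},\qquad \Dp=\chi\nabla\chi^{-1}=\nabla+\nabla\phi .
\]
Choose $\zeta\in C_c^\infty(\frac12,2)$ such that the functions $\zeta_j=\zeta(2^jd)$, $j\ge0$, form a partition of unity in $B$. Put
\[
\kappa_j=4^j,\qquad \ell_j=\tfrac R{100}\,\kappa_j^{-1+\eps}.
\]
Within distance $10\ell_j$ of $\supp\zeta_j$ we have $d\asymp2^{-j}$ and
\begin{equation}\label{eq:sizes}
|\nabla^n\phi|\le C_n2^{j(n+1)},\qquad |\nabla^n\zeta_j|\le C_n2^{jn},\qquad |\nabla\phi|\asymp\kappa_j\ \text{ if }j\ge3 .
\end{equation}
Note also that $\ell_j\le2^{-3j/2}$. We use the norms
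\[
\|h\|_{r,\ell}=\|(1-\ell^2\Delta)^{r/2}h\|_{L^2(\R^3)},\qquad [h]_{r,\mu}^2=\sum_{j\ge0}\kappa_j^{2\mu}\|\zeta_jh\|_{r,\ell_j}^2,
\]
and write $(\cdot,\cdot)_{r,\mu}$ for the scalar product of $[\,\cdot\,]_{r,\mu}$. The norm $[h]_{r,\mu}$ increases with $r$ and $\mu$. By H\"older's inequality its logarithm is a convex function of $(r,\mu)$, and
\[
|(h,h')_{r,\mu}|\le[h]_{r-r',\mu-\mu'}\,[h']_{r+r',\mu+\mu'}.
\]

A function whose derivatives of order $n$ are $O(\ell^{-n})$ is a bounded multiplier for $\|\cdot\|_{r,\ell}$. Moreover $\ell_{j\pm1}\asymp\ell_j$, and $\sum_{|i-j|\le1}\zeta_i=1$ near $\supp\zeta_j$. Hence \eqref{eq:sizes} gives
\begin{equation}\label{eq:calc}
\begin{aligned}
{}[\nabla h]_{r,\mu}&\lesssim[h]_{r+1,\mu+1-\eps}, &\qquad [h\nabla\phi]_{r,\mu}&\lesssim[h]_{r,\mu+1},\\
[h\Delta\phi]_{r,\mu}&\lesssim[h]_{r,\mu+3/2}, & [\Dp h]_{r,\mu}&\lesssim[h]_{r+1,\mu+1}.
\end{aligned}
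\end{equation}
If $\|\mathsf m\|_{C^\gamma(B')}\le\Lambda$, then
\begin{equation}\label{eq:mult}
[\mathsf mh]_{r,\mu}\lesssim[h]_{r,\mu}\quad(|r|\le s),\qquad
[\mathsf mh]_{r,\mu}\lesssim[h]_{r,\mu}+[h]_{-s,\mu-s(1-\eps)}\quad(r\le-s).
\end{equation}
To see this, cut $\mathsf m$ off outside $B$ and write $\mathsf m(\ell_j\,\cdot)=\mathsf m'+\mathsf m''$, where $\mathsf m'$ is a smooth truncation to frequencies $O(1)$. All derivatives of $\mathsf m'$ are bounded, and $\|\mathsf m''\|_{C^\gamma}\lesssim\ell_j^\gamma\le\ell_j^s$. Now apply Lemma \ref{lem:mult}.

\subsection{The main argument}
Put
\[
f=\chi w,\qquad F=\chi G,\qquad X=\chi\curl w=\Dp\times f .
\]
Then $\Dp\cdot f=0$. By \eqref{eq:JK} and \eqref{eq:mult},
\begin{equation}\label{eq:fF}
[F]_{r,\mu}\asymp[f]_{r,\mu}\qquad\text{for }|r|\le s .
\end{equation}
With $e_1,e_2,e_3$ the standard basis of $\R^3$, equation \eqref{eq:lin} gives $dX=\Phi\,dt+\sum\Psi_{l,n,i}\,d\beta_i^{l,n}$, where
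\[
\Phi=\Dp^2X-\Phi_b,\qquad \Phi_b=\Dp\times\big(\Dp\cdot(b\otimes f+f\otimes b)\big),\qquad \Psi_{l,n,i}=\Dp\times(F_l\sigma_ne_i),
\]
and $\Dp^2=\Delta+2\nabla\phi\cdot\nabla+|\nabla\phi|^2+\Delta\phi$. We work with the quantities
\[
Y=[X]^2_{-N,0},\quad \Gamma=[X]^2_{-N,1},\quad Z=[X]^2_{-1,\mu_2},\quad I=[F]^2_{-a,\mu_0},\quad H_r=[f]^2_{r,\mu_1}.
\]
Since $\chi^2\le\exp(-2^j)$ on $\supp\zeta_j$, all norms used below are finite when $w\in H^1(B')$. Clearly $Y>0$ if and only if $\curl w\not\equiv0$ in $B$.

Apply Theorem \ref{thm:Ito} to the sequence $(\zeta_jX)_j$ in the corresponding weighted direct sums of Sobolev spaces. It shows that $Y$ and $Z$ are continuous It\^o processes on $[0,\tau]$, with drifts $A+\Sigma$ and $A_Z$ respectively, where
\[
A=2(\Phi,X)_{-N,0},\qquad \Sigma=\sum[\Psi_{l,n,i}]^2_{-N,0},\qquad A_Z=2(\Phi,X)_{-1,\mu_2}+\sum[\Psi_{l,n,i}]^2_{-1,\mu_2}.
\]
While $Y>0$, the drift of $\log Y$ is $(A+\Xi)/Y$, where
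\[
\Xi=\Sigma-\frac2Y\sum(X,\Psi_{l,n,i})^2_{-N,0}.
\]
Define the quotients
\[
\lambda_1=\frac\Gamma Y\ge1,\qquad \lambda_2=\frac IY,\qquad \lambda_3=\frac{H_1}{Y+Z}.
\]
The next three estimates are deterministic. They hold at every time at which $Y>0$, $w\in H^1(B')$ and \eqref{eq:JK} is satisfied. Their proofs are postponed to Section \ref{sec:lemmas}.

\begin{lemma}\label{lem:noise}
$\Xi\ge cI$.
\end{lemma}

\begin{lemma}\label{lem:drift}
With $\delta=1/(N-1)$,
\[
A/Y\ge c\lambda_1-C\lambda_1^{1-\eps/2}(1+\lambda_2\lambda_3^a)^\delta-C\lambda_1^{1/8}\lambda_2^{1/2}\lambda_3^{5/16}.
\]
\end{lemma}

\begin{lemma}\label{lem:Z}
$A_Z+\Sigma\le-cH_1+C\Gamma+C[F]^2_{-a,\mu_0+\eps}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Let $M$ be large. Put $\theta=M^{-5\eps}$ and $\tau_M=\tau\wedge\inf\{t:Y(t)\le e^{-M}\}$, and consider
\[
V=(1+\theta)\log Y-\theta\log(Y+Z)\le\log Y .
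\]
The second order It\^o term of $-\theta\log(Y+Z)$ is nonnegative, and so is $\Xi$. Hence on $[0,\tau_M)$ the drift $\mathfrak a$ of $V$ satisfies
\begin{equation}\label{eq:a}
\mathfrak a\ge\Big(1+\frac{\theta Z}{Y+Z}\Big)\frac AY+\frac\Xi Y-\theta\,\frac{A_Z+\Sigma}{Y+Z}.
\end{equation}
The factor in front of $A/Y$ lies in $[1,2]$. Splitting the sum over $j$ at $2^j=2M$, and using $\chi^2\le\exp(-2^j)$ for the larger $j$, we find
\[
[F]^2_{-a,\mu_0+\eps}\le(2M)^{4\eps}I+Ce^{-M}\lesssim M^{4\eps}I+\Gamma\qquad\text{on }[0,\tau_M).
\]
By Lemma \ref{lem:Z} the last term of \eqref{eq:a} is therefore at least $c\theta\lambda_3-CM^{-\eps}(\lambda_1+\lambda_2)$.

Put $\bar\lambda=\lambda_1+\lambda_2+\theta\lambda_3\ge1$. By \eqref{eq:par}, $(1+a)\delta\le\eps/4$. For large $M$, Lemmas \ref{lem:noise} and \ref{lem:drift} and Young's inequality now give
\begin{equation}\label{eq:key}
\mathfrak a\ge c\bar\lambda-C\theta^{-\eps/4}\bar\lambda^{1-\eps/4}-C\theta^{-5/16}\bar\lambda^{15/16}\ge-C\theta^{-5}\ge-C_*M^{1/2}.
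\end{equation}

Fix an integer $n$, let $\Omega_n=\{Y(0)\ge1/n,\ Y(0)+Z(0)\le n\}\in\mathcal F_0$, and take $M>\log n$. On $\Omega_n$ we have $V(0)\ge-3\log n$. By \eqref{eq:JK} we also have $\log Y\le C_n$ on $[0,\tau]$, with $C_n\ge0$ independent of $M$. By \eqref{eq:key},
\[
\mathbf 1_{\Omega_n}\Big(C_n-V(t\wedge\tau_M)+C_*M^{1/2}(T-t\wedge\tau_M)\Big)
\]
is a nonnegative continuous local supermartingale, hence a supermartingale. If $Y$ vanishes somewhere in $[0,\tau]$, its value on $\Omega_n$ at time $T$ is at least $M$. Thus
\[
\mathbb P\Big(\Omega_n\cap\big\{\min_{[0,\tau]}Y=0\big\}\Big)\le\frac{C_n+3\log n+C_*TM^{1/2}}M .
\]
Let $M\to\infty$. Since $\bigcup_n\Omega_n=\{Y(0)>0\}$, the theorem follows.
\end{proof}

\subsection{Proofs of the lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:noise}]
In this proof $[\,\cdot\,]$ and $(\cdot,\cdot)$ carry the indices $(-N,0)$. For real scalar $h\in L^2(B)$ define the bounded quadratic form
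\[
\cQ(h)=\sum_{i=1}^3\Big([\chi\nabla h\times e_i]^2-\frac2Y(X,\chi\nabla h\times e_i)^2\Big),
\]
and extend it to complex $h$ as a Hermitian form. By \textbf{(A1)},
\begin{equation}\label{eq:Xi}
\Xi=\sum_l\sum_{k\in\mathbb Z^3}q_k\,\cQ(e^{ik\cdot x}G_l).
\end{equation}

\textbf{Step 1:} \emph{positivity.} For every unit vector $e$ we have $[\chi\nabla h\times e]^2=[\chi\nabla h]^2-[\chi\partial_eh]^2$. In particular $\sum_i[\chi\nabla h\times e_i]^2=2[\chi\nabla h]^2$. The map $e\mapsto(X,\chi\nabla h\times e)$ is linear, so there is a unit vector $e=e(h)$ with
\[
\sum_i(X,\chi\nabla h\times e_i)^2=(X,\chi\nabla h\times e)^2\le Y\big([\chi\nabla h]^2-[\chi\partial_eh]^2\big).
\]
Therefore
\begin{equation}\label{eq:pos}
\cQ(h)\ge2[\chi\partial_eh]^2\ge0 .
\end{equation}

\textbf{Step 2:} \emph{functions with small support.} Let $\dist(y,\supp\zeta_j)\le\ell_j$, and let $h$ be supported in the ball $B(y,\ell_j)$. We claim that
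\begin{equation}\label{eq:bump}
\cQ(h)\gtrsim\ell_j^{-5}\Big|\int\zeta_j\chi h\,dx\Big|^2 .
\end{equation}
Choose the sign of $e$ in \eqref{eq:pos} so that $e\cdot\nabla\phi(y)\ge0$. Let $\omega$ be a standard cut-off supported in $B(y,3\ell_j)$ and equal to $1$ on $B(y,2\ell_j)$. Put
\[
\vartheta(x)=\omega(x)\int_0^{6\ell_j}e^{\phi(x)-\phi(x+\varrho e)}(\omega\zeta_j)(x+\varrho e)\,d\varrho .
\]
In $B(y,2\ell_j)$ we have $\partial_e(\chi\vartheta)=-\chi\zeta_j$. Hence $\int\zeta_j\chi h=\lb\chi\partial_eh,\vartheta\rb$.

By the choice of sign and \eqref{eq:sizes}, the exponent is at most $C\ell_j^22^{3j}\le C$. Its derivatives of order $n\ge1$ in $x$ are $O(\ell_j2^{j(n+2)})=O(\ell_j^{-n})$. So $|\nabla^n\vartheta|\lesssim\ell_j^{1-n}$ for $n\le N$, and $\|\vartheta\|_{N,\ell_j}\lesssim\ell_j^{5/2}$. Only those $\zeta_i$ with $|i-j|\le C$ meet the support of $\vartheta$. Thus $|\lb\chi\partial_eh,\vartheta\rb|\lesssim\ell_j^{5/2}[\chi\partial_eh]$, which proves \eqref{eq:bump}.

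\textbf{Step 3:} \emph{decomposition of the covariance.} Let $\rho\in C_c^\infty(B(0,1))$ be even with integral $1$, and let $\rho_r=r^{-3}\rho(\cdot/r)$. Then
\begin{equation}\label{eq:scales}
\int_0^1r^{2a}|\hat\rho(r\xi)|^2\,\frac{dr}r\asymp\lb\xi\rb^{-2a}.
\end{equation}
Expanding $\rho_r$ in a Fourier series on $\T^3$ gives
\[
\int_{\T^3}\cQ\big(\rho_r(\cdot-y)G_l\big)\,dy=(2\pi)^{-3}\sum_k|\hat\rho(rk)|^2\,\cQ(e^{ik\cdot x}G_l).
\]
Since $\cQ\ge0$, we deduce from \eqref{eq:Xi}, \eqref{eq:scales} and \textbf{(A1)} that
\[
\Xi\gtrsim\sum_l\int_0^1r^{2a}\int_{\T^3}\cQ\big(\rho_r(\cdot-y)G_l\big)\,dy\,\frac{dr}r .
\]
The $\ell_j$-neighbourhoods of the sets $\supp\zeta_j$ have bounded overlap. So \eqref{eq:bump} and \eqref{eq:scales} yield
\[
\Xi\gtrsim\sum_j\ell_j^{-5}\int_0^{\ell_j}r^{2a}\|\rho_r*(\zeta_jF)\|^2_{L^2}\,\frac{dr}r\asymp\sum_j\ell_j^{2a-5}\|\zeta_jF\|^2_{-a,\ell_j}.
\]
Finally, $\ell_j^{2a-5}=\ell_j^{2\alpha-2}\asymp\kappa_j^{2\mu_0}$.
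\end{proof}

The other two proofs use the following estimate. It reflects the ellipticity of the conjugated div--curl system at frequencies well below $|\nabla\phi|$.

\begin{lemma}\label{lem:ell}
If $\|\mathsf m\|_{C^\gamma(B')}\le\Lambda$, then $[\mathsf mf]^2_{-N+2,7/4}\lesssim\Gamma+H_{-s}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ell}]
We have $\nabla\phi\times f=X-\curl f$ and $\nabla\phi\cdot f=-\diver f$. Hence
\[
|\nabla\phi|^2f=-(\diver f)\nabla\phi-\nabla\phi\times(X-\curl f).
\]
For $j\ge3$, $\kappa_j|\nabla\phi|^{-2}\nabla\phi$ is a bounded multiplier near $\supp\zeta_j$, by \eqref{eq:sizes}. For $j\le2$ all the weights are comparable to $1$. Therefore $E=[f]_{-N,2}$ satisfies
\[
E\lesssim\Gamma^{1/2}+[f]_{-N+1,2-\eps}.
\]
Let $\delta'=2/(N-s)$. By \eqref{eq:par}, $2(1-\delta')+\delta'\mu_1\ge2-\eps$. Convexity then gives
\[
[f]_{-N+1,2-\eps}\le[f]_{-N+2,2-\eps}\le E^{1-\delta'}H_{-s}^{\delta'/2}.
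\]
By Young's inequality $E^2\lesssim\Gamma+H_{-s}$, and the same bound follows for $[f]^2_{-N+2,2-\eps}$. It remains to apply the second part of \eqref{eq:mult} and the first condition in \eqref{eq:par}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:drift}]
\textbf{Step 1:} \emph{interpolation.} We show that
\begin{equation}\label{eq:interp}
H_0/Y\lesssim1+\lambda_2\lambda_3^a,\qquad H_{-s}/Y\lesssim1+\lambda_2\lambda_3^{5/8}.
\end{equation}
This is clear if $H_0\le Y$, so let $H_0>Y$. By \eqref{eq:calc}, $Z\lesssim[f]^2_{0,\mu_2+1}\le H_0$. Hence $H_1/H_0\lesssim\lambda_3$.

The function $r\mapsto\log[F]^2_{r,\mu_1}$ is convex. By \eqref{eq:fF} and $H_{1/2}^2\le H_0H_1$, its mean slope on $[0,\frac12]$ is at most $\log(CH_1/H_0)$. The same bound holds for its slopes on $[-a,0]$. Since $\mu_1\le\mu_0$, we obtain
\[
[F]^2_{r,\mu_1}\lesssim I\lambda_3^{a+r}\qquad\text{for }-a\le r\le0 .
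\]
Take $r=0$ and $r=-s$, and use \eqref{eq:fF} and $a-s=\frac58$. This gives \eqref{eq:interp}.

\textbf{Step 2:} \emph{the Laplacian.} For large $j$, extend $\kappa_j^{-2}|\nabla\phi|^2$ from $\supp\zeta_j$ to a function $\mathsf m_j\ge c$ on $\R^3$ with $|\nabla^n\mathsf m_j|\le C_n2^{jn}$. Let $\mathsf L$ be the differential operator $(1-\ell_j^2\Delta)^{N/2}$. By the Leibniz rule and duality, the norm of $\mathsf L^{-1}\mathsf m_j\mathsf L-\mathsf m_j$ on $L^2$ is $O(2^j\ell_j)$, which tends to $0$. So for all large $j$,
\[
\lb\mathsf L^{-1}(\mathsf m_j\zeta_jX),\mathsf L^{-1}(\zeta_jX)\rb\ge c\|\zeta_jX\|^2_{-N,\ell_j}.
\]
The finitely many remaining $j$ contribute $O(Y)$. Thus
\[
(|\nabla\phi|^2X,X)_{-N,0}\ge c\Gamma-CY .
\]
Let $E_1=[X]_{-N+1,1-\eps}\ge Y^{1/2}$. By \eqref{eq:calc},
\[
|(\Delta X,X)_{-N,0}|\le[\Delta X]_{-N-1,-1+\eps}E_1\lesssim E_1^2,\qquad
|(2\nabla\phi\cdot\nabla X+X\Delta\phi,X)_{-N,0}|\lesssim E_1\Gamma^{1/2}.
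\]
Consequently
\begin{equation}\label{eq:lap}
(\Dp^2X,X)_{-N,0}\ge c\Gamma-CE_1^2 .
\end{equation}
By \eqref{eq:par}, $(1-\delta)(1-\eps/2)+\delta(\mu_1-1)\ge1-\eps$. Convexity and \eqref{eq:calc} therefore give
\[
E_1^2\le[X]^{2(1-\delta)}_{-N,1-\eps/2}\,[X]^{2\delta}_{-1,\mu_1-1}\lesssim\big(Y^{\eps/2}\Gamma^{1-\eps/2}\big)^{1-\delta}H_0^\delta .
\]
With \eqref{eq:interp} and $\lambda_1\ge1$ this yields
\begin{equation}\label{eq:E1}
E_1^2/Y\lesssim\lambda_1^{1-\eps/2}(1+\lambda_2\lambda_3^a)^\delta .
\end{equation}

\textbf{Step 3:} \emph{the convective term.} By \eqref{eq:calc}, Lemma \ref{lem:ell} and convexity,
\[
|(\Phi_b,X)_{-N,0}|\le[\Phi_b]_{-N,-1/4}[X]_{-N,1/4}\lesssim(\Gamma+H_{-s})^{1/2}\,Y^{3/8}\Gamma^{1/8}.
\]
By \eqref{eq:interp} the right-hand side is at most $CY\big(\lambda_1^{5/8}+\lambda_1^{1/8}\lambda_2^{1/2}\lambda_3^{5/16}\big)$. Since $\lambda_1^{5/8}\le\lambda_1^{1-\eps/2}$, the lemma follows from this bound, \eqref{eq:lap} and \eqref{eq:E1}.
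\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Z}]
\textbf{Step 1:} \emph{the term $\Sigma$.} For $\ell\le1$ and $\xi\in\R^3$,
\[
\sum_kq_k\lb\ell(\xi+k)\rb^{2-2N}\lesssim\lb\ell\xi\rb^{2-2N}+\ell^{2\alpha}\lb\ell\xi\rb^{-2a}.
\]
For $\ell|\xi|\le1$ this follows from $\sum q_k<\infty$. For $\ell|\xi|>1$, the terms with $|k|\le|\xi|/2$ give the first summand, and the others give at most $C|\xi|^{-2a}\ell^{-3}$. Note that $1-\alpha(1-\eps)=\mu_0+\eps$. Using \eqref{eq:calc}, and then Lemma \ref{lem:ell} with $\mathsf m=J$, we get
\begin{equation}\label{eq:Sigma}
\Sigma\lesssim\sum_n[F\sigma_n]^2_{-N+1,1}\lesssim[F]^2_{-N+1,1}+[F]^2_{-a,\mu_0+\eps}\lesssim\Gamma+H_{-s}+[F]^2_{-a,\mu_0+\eps}.
\end{equation}

\textbf{Step 2:} \emph{the term $A_Z$.} Put
\[
E_2=[X]_{0,\mu_2+1-\eps}=[X]_{0,\mu_1-1+\eps},\qquad E_3=[f]_{0,\mu_2+2}=[f]_{0,\mu_1+2\eps}.
\]
By \eqref{eq:calc}, $[X]_{-1,\mu_2+1}\lesssim E_3$. We have the identity
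\[
\lb(1-\ell^2\Delta)^{-1}\Delta h,h\rb=-\ell^{-2}\big(\|h\|^2_{0,\ell}-\|h\|^2_{-1,\ell}\big).
\]
Moreover, $X\mapsto\zeta_j\Dp^2X-\Delta(\zeta_jX)$ is a first order operator. Its first and zero order coefficients are multipliers of size $\kappa_j$ and $\kappa_j^2$ respectively. Hence
\[
(\Dp^2X,X)_{-1,\mu_2}\le-E_2^2+C(E_2+E_3)E_3 .
\]
Since $b$, $J$ and $\sum\sigma_n^2$ are bounded,
\[
|(\Phi_b,X)_{-1,\mu_2}|\le[\Phi_b]_{-2,\mu_2}[X]_{0,\mu_2}\lesssim E_3E_2,\qquad \sum[\Psi_{l,n,i}]^2_{-1,\mu_2}\lesssim E_3^2 .
\]
Next apply $\|\nabla h\|_{L^2}^2=\|\curl h\|_{L^2}^2+\|\diver h\|_{L^2}^2$ to $h=\zeta_jf$. Both $\curl h-\zeta_jX$ and $\diver h$ are $O(\kappa_j|f|)$ and are supported in $\supp\zeta_j$. This gives $H_1\lesssim E_2^2+E_3^2$. Altogether,
\begin{equation}\label{eq:AZ}
A_Z\le-cH_1+CE_3^2 .
\end{equation}

By \eqref{eq:fF}, convexity and the definition of $\mu_1$,
\[
H_{-s}\le E_3^2\asymp[F]^2_{0,\mu_1+2\eps}\le\big([F]^2_{1/2,\mu_1}\big)^{\frac{2a}{1+2a}}I^{\frac1{1+2a}}\lesssim H_1^{\frac{2a}{1+2a}}I^{\frac1{1+2a}}.
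\]
Add \eqref{eq:Sigma} and \eqref{eq:AZ}, and use Young's inequality and $I\le[F]^2_{-a,\mu_0+\eps}$. This proves the lemma, and with it Theorems \ref{thm:lin} and \ref{thm:NS}.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\subsection{Backward uniqueness for weak solutions}
The following is immediate from Theorem \ref{thm:NS}. For (ii), take $u_2=0$.

\begin{corollary}\label{cor:BU}
Assume \textbf{\emph{(A1)}} and \textbf{\emph{(A2)}}, and let $\cO$ be the torus or a bounded domain.

\emph{(i)} If $u_1,u_2$ are suitable weak solutions and $\tau$ is any $[0,T]$-valued random variable, then almost surely on $\{u_1(\tau)=u_2(\tau)\}$ we have $u_1=u_2$ on $[0,\tau]$. In particular, two solutions which start from the same datum and separate never meet again.

\emph{(ii)} If $g(0)=0$ and $u$ is a suitable weak solution, then almost surely on $\{u(0)\ne0\}$ the support of $\curl u(t)$ is the whole of $\cO$ for every $t\in(0,T]$.
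\end{corollary}

\begin{example}
A solution of the periodic or no-slip problem with paths in $C_tH^1\cap L^2_tH^2$ is suitable. Take for $z$ the stochastic convolution with the Stokes semigroup. It lies in $L^2_tH^1\cap C_tH^\theta$ for all $\theta<1$, and \eqref{eq:LEI} holds with equality.
\end{example}

\begin{remark}
For Lipschitz $g$ and initial data in $L^2(\T^3)$, Definition \ref{def:sol} describes the martingale solutions given by Leray's construction. One mollifies the advecting velocity, so that the analogue of \eqref{eq:LEI} is an equality. The compactness method of \cite{FG} gives, on a new probability space, convergence of $u$ strongly in $L^3_{t,x}$ and weakly in $L^2_tH^1_x$, and of $z$ in $C_tL^m_x$. The inequality passes to the limit as in \cite{Ro}. We only indicate this standard construction, since none of our statements depends on it.
\end{remark}

\subsection{Failure of exact controllability}
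Without noise, the Navier--Stokes equations are locally exactly controllable to regular trajectories by a force supported in any ball \cite{FGIP}. Theorem \ref{thm:NS} imposes nothing outside $\cO$, so it rules this out for \eqref{eq:SNS}.

\begin{corollary}
Assume \textbf{\emph{(A1)}} and \textbf{\emph{(A2)}}. Let $\bar u$ be a trajectory, and let $u$ be the state produced by adapted controls acting on the boundary or in a closed subset of the fluid domain, in the drift or in the noise. Let $\cO$ be a component of the uncontrolled region, in which $u$ and $\bar u$ are suitable weak solutions. If $u(0)\not\equiv\bar u(0)$ in $\cO$ almost surely, then
\[
\mathbb P\big(u(t)=\bar u(t)\text{ for some }t\le T\big)=0 .
\]
\end{corollary}

Thus the target cannot be reached even with positive probability. By contrast, L\"u and Wang \cite{LW} prove null controllability for a scalar equation with an analytic noise coefficient. This suggests that the lower bound on $q_k$ in \textbf{(A1)} cannot simply be dropped.

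\subsection{The noise is necessary}

\begin{example}
Let $g=0$ and let $\cO$ be a ball. Take a nonzero function $h$ of Gevrey order $3/2$ with compact support in $(0,T)$, and form Tychonoff's solution of the heat equation,
\[
\Theta(x_2,t)=\sum_{n\ge0}h^{(n)}(t)\frac{x_2^{2n}}{(2n)!}.
\]
Then $u=(\Theta,0,0)$ is a smooth solution of \eqref{eq:SNS} with zero pressure. It vanishes at time $T$, although its vorticity does not vanish identically. So Theorems \ref{thm:NS} and \ref{thm:lin} fail for $g=0$, while they hold for $g(u)=\eta u$ with every $\eta\ne0$.
\end{example}

\appendix

\section{Known results used in the proofs}

Write $Q_r=B(0,r)\times(-r^2,0]$.

\begin{theorem}[{\cite[Theorem 2.2]{JS}}]\label{thm:JS}
Let $m>5$ and let $\bar z$ be divergence-free with $\|\bar z\|_{L^m(Q_1)}\le1$. Let $\bar v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ be divergence-free and let $\bar p\in L^{3/2}$. Suppose that in $Q_1$, in the sense of distributions,
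\begin{gather}
\partial_t\bar v-\Delta\bar v+(\bar v+\bar z)\cdot\nabla\bar v+\diver(\bar z\otimes\bar v)+\nabla\bar p=0,\label{eq:JS1}\\
(\partial_t-\Delta)\tfrac{|\bar v|^2}2+|\nabla\bar v|^2+\diver\Big(\tfrac{|\bar v|^2}2(\bar v+\bar z)+\bar p\,\bar v\Big)+\bar v\cdot\diver(\bar z\otimes\bar v)\le0,\label{eq:JS2}
\end{gather}
where $\diver(\bar z\otimes\bar v)_i=\partial_j(\bar z_i\bar v_j)$. There is $\eps_1=\eps_1(m)>0$ such that, if $\int_{Q_1}(|\bar v|^3+|\bar p|^{3/2})\le\eps_1$, then $\bar v$ is bounded and H\"older continuous in $Q_{1/2}$.
\end{theorem}

\begin{theorem}[Factorization, see \cite{Br}]\label{thm:conv}
Let $2\le r<\infty$ and $\mu\ge0$. Let $\beta_n$ be independent real Brownian motions and let $h_n$ be progressively measurable vector fields on $\T^3$. Suppose that $\mathbb E'\|\sum_n\xi_nh_n(t)\|^2_{H^{\mu,r}}$ is bounded by a deterministic constant, where $\mathbb E'$ is the expectation over auxiliary independent standard Gaussian variables $\xi_n$. Then $\sum_n\int_0^te^{(t-t')\Delta}\Pi h_n\,d\beta_n$ has a version with paths in $C([0,T];H^{\mu+\theta,r}(\T^3))$ for every $\theta<1$.
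\end{theorem}

\begin{theorem}[It\^o formula, \cite{KR,Pa}]\label{thm:Ito}
Let $\mathsf V\subset\mathsf H\subset\mathsf V'$ be a Gelfand triple of separable Hilbert spaces. Let $dX=\Phi\,dt+\sum\Psi_n\,d\beta_n$ on $[0,\tau]$, with $X(0)\in\mathsf H$ and progressively measurable $X,\Phi,\Psi_n$. Suppose that almost surely
\[
\int_0^\tau\Big(\|X\|^2_{\mathsf V}+\|\Phi\|^2_{\mathsf V'}+\sum_n\|\Psi_n\|^2_{\mathsf H}\Big)\,dt<\infty .
\]
Then $X$ is continuous in $\mathsf H$, and
\[
d\|X\|^2_{\mathsf H}=\Big(2\lb\Phi,X\rb_{\mathsf V',\mathsf V}+\sum_n\|\Psi_n\|^2_{\mathsf H}\Big)\,dt+2\sum_n(X,\Psi_n)_{\mathsf H}\,d\beta_n .
\]
\end{theorem}

\begin{lemma}[{\cite[Section 2.8]{Tr}}]\label{lem:mult}
If $|\mu|<\gamma$ and $1<r<\infty$, then $\|\mathsf mh\|_{H^{\mu,r}}\le C\|\mathsf m\|_{C^\gamma}\|h\|_{H^{\mu,r}}$, on $\R^3$ and on $\T^3$.
\end{lemma}

\end{document}
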